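\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\lw}{\mathrm{low}}

\title{Which Hyperbolic Virtually Special Groups are Subgroup Separable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the subgroup separable groups among hyperbolic virtually compact special groups. They are exactly those that are virtually hyperbolic relative to closed hyperbolic 3-manifold groups, with all finitely generated subgroups relatively quasiconvex. In particular, in the absence of closed hyperbolic 3-manifold subgroups, subgroup separability is equivalent to local quasiconvexity.
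\end{abstract}

\section{Introduction}

A group is \emph{subgroup separable} (LERF) if all its finitely generated subgroups are closed in the profinite topology. This property is the starting point for several finer ones. Chagas and Zalesskii \cite{CZ} used it to show that hyperbolic 3-manifold groups are subgroup conjugacy separable. They obtained the same conclusion for the infinite subgroups of every hyperbolic, virtually compact special, subgroup separable group.

The first two of these hypotheses are well understood. By Agol's theorem \cite{A2} they hold for every hyperbolic group acting geometrically on a CAT(0) cube complex. The third is known to hold for two quite different reasons. Quasiconvex subgroups are separable \cite{HW}, so it holds if the group is \emph{locally quasiconvex}, that is, if all finitely generated subgroups are quasiconvex. It also holds for closed hyperbolic 3-manifold groups \cite{A2}, because their other finitely generated subgroups are virtual fibres.

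We prove that there is no third reason. Call a group \emph{fibred} if it maps onto $\Z$ with infinite finitely generated kernel.

\begin{thm}\label{main}
For a hyperbolic virtually compact special group $G$ the following are equivalent.
\begin{enumerate}
\item[(i)] $G$ is subgroup separable.
\item[(ii)] Every fibred quasiconvex subgroup of $G$ is virtually the fundamental group of a closed hyperbolic 3-manifold.
\item[(iii)] Some finite index subgroup $G_0$ of $G$ is hyperbolic relative to a finite, possibly empty, family of closed hyperbolic 3-manifold groups, and every finitely generated subgroup of $G_0$ is relatively quasiconvex.
\end{enumerate}
\end{thm}

This determines the groups to which the general theorem of \cite{CZ} applies. We do not decide whether subgroup conjugacy separability in turn implies (i).

\begin{cor}\label{lqc}
A hyperbolic virtually compact special group that contains no closed hyperbolic 3-manifold group is subgroup separable if and only if it is locally quasiconvex.
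\end{cor}

Theorem \ref{main} rests on two independent results. The first is an analogue of subgroup tameness for Kleinian groups, and it assumes nothing about separability.

\begin{thm}\label{tame}
Every hyperbolic virtually compact special group has a finite index subgroup $G_0$ that is hyperbolic relative to a finite, possibly empty, family of fibred quasiconvex subgroups, in such a way that every finitely generated subgroup of $G_0$ is relatively quasiconvex.
\end{thm}

The second says that subgroup separability recognises 3-manifolds.

\begin{thm}\label{fibred}
A hyperbolic, virtually compact special, virtually fibred group is subgroup separable if and only if it is virtually the fundamental group of a closed hyperbolic 3-manifold.
\end{thm}

By Kielak's theorem \cite{Ki}, Theorem \ref{fibred} covers all non-elementary hyperbolic virtually compact special groups with $b_1^{(2)}=0$.

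Failure of subgroup separability was previously known for particular constructions. These include the groups of Rips \cite{Ri}, some hyperbolic free-by-cyclic groups \cite{LNW}, and Sun's theorems on arithmetic hyperbolic manifolds and on amalgams of hyperbolic 3-manifold groups \cite{S1,S2}. Theorem \ref{fibred} applies to every closed hyperbolic manifold of dimension at least four with cubulated fundamental group. It also applies to every hyperbolic group $F_n\rtimes\Z$ with $n\ge2$, since these are cubulated \cite{HaW}, and so answers a question of Kudlinska \cite{Ku}. The closest precedent for Theorem \ref{tame} is Linton's theorem \cite{Li} for mapping tori of free groups.

Several ideas are borrowed. In Section 3, the relative use of Kielak's theorem is suggested by \cite{KL}. The descending chain of free factors and the plan of the proof follow \cite{FH,Li}, the retractions are modelled on \cite{Mit}, and Proposition \ref{sep} follows \cite{MMP}. In Section 4, Lemma \ref{amalgam} is an algebraic form of Sun's argument \cite{S2}. The intervals in Proposition \ref{cut} form a pretree in the sense of \cite{Bo1}, the detours in Lemma \ref{avoid} resemble those of \cite{MS}, and Lemma \ref{cone} adapts the description of the Bieri--Neumann--Strebel invariant in \cite{DKL}.

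\section{Preliminaries}

A group is \emph{special} if it is the fundamental group of a compact special cube complex with two-sided hyperplanes. Special groups embed in right-angled Artin groups \cite{HW}. They are therefore residually torsion-free nilpotent, and each of their non-trivial subgroups maps onto $\Z$.

Let $G$ be hyperbolic and special, and let $X$ be the universal cover of the cube complex. We write $\gamma^\pm\in\partial G$ for the fixed points of $\gamma\neq1$, and $(x\cdot y)_g$ for Gromov products. We use the following facts.

\begin{enumerate}
\item[(S1)] Quasiconvex subgroups are separable, are virtual retracts and are virtually compact special \cite{HW}. Every product of finitely many cosets of quasiconvex subgroups is closed in the profinite topology \cite[Theorem 1.1]{Min}.
\item[(S2)] If $Q$ is quasiconvex and no non-trivial power of $a$ lies in $Q$, then by ping-pong $\langle Q,a^k\rangle=Q*\langle a^k\rangle$ is quasiconvex for large $k$. If $A_1,A_2$ are quasiconvex and $C=A_1\cap A_2$, then there are finite index subgroups $A_i'\le A_i$ containing $C$ with $\langle A_1',A_2'\rangle=A_1'*_CA_2'$. This follows from \cite[Theorem 1]{Gi} and (S1).
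\item[(S3)] Every $\gamma\ne1$ has a combinatorial axis in $X$ \cite{Ha}. Let $W$ be a hyperplane crossing it. The hyperplanes $\gamma^kW$ are distinct, so the quasiconvex subgroup $\mathrm{Stab}(W)$ contains no non-trivial power of $\gamma$. Hence $\gamma^\pm$ lie outside the limit set of $W$, on opposite sides, and $W$ has bounded projection to the axis.
\end{enumerate}

For relative hyperbolicity we refer to \cite{Hr}. A hyperbolic group is hyperbolic relative to any finite malnormal family of quasiconvex subgroups \cite[Theorem 7.11]{Bo2}. Suppose that a relatively hyperbolic group acts on a connected graph with trivial edge stabilizers and finitely many orbits of edges, and that the vertices with non-trivial stabilizer correspond bijectively to the conjugates of the peripheral subgroups. Then a subgroup is relatively quasiconvex if it preserves a non-empty, connected, quasi-isometrically embedded subgraph with finite quotient \cite{MPW}.

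\begin{lem}\label{meet}
Let a group act on a tree with trivial edge stabilizers. Suppose that subgroups $K_1,K_2$ preserve subtrees $Z_1,Z_2$ having $m_1,m_2$ orbits of oriented edges. Then $Z_1\cap Z_2$ has at most $m_1m_2$ orbits of oriented edges under $K_1\cap K_2$.
\end{lem}

\begin{proof}
If two oriented edges lie in one $K_1$-orbit and in one $K_2$-orbit, then the unique element carrying one to the other lies in $K_1\cap K_2$.
\end{proof}

Let a group $G$ act freely and cocompactly on a connected graph $\Gamma$, and let $u\colon G\to\R$ be a non-zero homomorphism. A \emph{$u$-height} is a function $h$ on the vertices with $h(gx)=u(g)+h(x)$. One writes $u\in\Sigma(G)$ if there is $D$ such that, for every $r$, any two vertices of height at least $r$ are joined by a path of height at least $r-D$. This does not depend on $\Gamma$ or $h$, and it is unaffected by passing to a finite index subgroup. The set $\Sigma(G)$ is open \cite{BNS}.

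If $u$ has cyclic image, then $\ker u$ is finitely generated exactly when $\pm u\in\Sigma(G)$. If only one of $\pm u$ lies in $\Sigma(G)$, then $G$ is a properly ascending HNN-extension of a finitely generated subgroup, and that subgroup is not separable \cite{BNS,LNW}. Thus:
\begin{equation}\label{sym}
\text{if $G$ is subgroup separable and $u(G)\cong\Z$, then }\ u\in\Sigma(G)\iff -u\in\Sigma(G).
\end{equation}

\begin{lem}\label{push}
Let $F\colon\Gamma\to\Gamma$ be an equivariant map sending vertices to vertices and edges to edge paths. If $F$ raises the minimal height of every vertex and every edge by at least $1$, then $u\in\Sigma(G)$.
\end{lem}

\begin{proof}
Join $x$ to $y$ by any path. Its image under $F^k$ is as high as we like. Join $x$ to $F^kx$ through $Fx,F^2x,\dots$ by paths of bounded length, and do the same for $y$.
\end{proof}

\section{General results}

In this section we prove Theorem \ref{tame} and derive a criterion for subgroup separability. We start with a splitting.

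\begin{pro}\label{split}
Every infinite special group $G$ has a finite index subgroup of the form $\langle A,t\mid tB^-t^{-1}=B^+\rangle$, where $A$ is finitely generated and $A=B^-*F^-=B^+*F^+$ with $F^\pm$ free.
\end{pro}

\begin{proof}
We may assume that $G$ is RFRS \cite{A1}. We use three facts from \cite{Ki}.
\begin{itemize}
\item The ring $\Q G$ embeds in a skew field $\cD(G)$, and $\dim H_1(G;\cD(G))=b_1^{(2)}(G)$.
\item If $\psi\colon G\to\Z$ has kernel $N$ and $\psi(t)=\pm1$, then $\cD(G)$ embeds in the skew field $\cD(N)((t))$ of twisted Laurent series.
\item Suppose that a finite complex of free $\Q G$-modules has no homology over $\cD(G)$ in degrees at most $1$. Then there are a finite index subgroup $H$ and a non-empty open set $U=-U\subseteq H^1(H;\R)$ such that the same holds over the Novikov ring of $(H,\psi)$ for all $\psi\in U$ \cite[Theorem 5.2]{Ki}.
\end{itemize}

\emph{Step 1: the HNN-extension.} Let $Y$ be the Cayley 2-complex of a finite presentation of $G$ with generators $s_0,\dots,s_d$, where $s_0$ has infinite order in $H_1(G)$. Put $\beta=b_1^{(2)}(G)$. The augmentation ideal tensored with $\cD(G)$ has dimension $\beta+1$, and we may assume that $s_0-1,\dots,s_\beta-1$ form a basis. Call an edge \emph{vertical} if its label is $s_0$, a \emph{sink} if its label is one of $s_1,\dots,s_\beta$, and \emph{ordinary} otherwise.

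Apply the third fact to the chain complex of $Y$ relative to the vertices, vertical edges and sinks. We obtain $H$ and an epimorphism $\psi\colon H\to\Z$ for which the first homology vanishes over the Novikov rings of $\psi$ and $-\psi$. Since $U$ is open, we can arrange that $\psi$ is non-zero on every vertical loop in $H\backslash Y$. Let $N=\ker\psi$. The number of $H$-orbits of sinks is $\beta'=\beta[G:H]=b_1^{(2)}(H)$.

Give the edges integer $\psi$-heights $h$. An ordinary edge $e$ bounds a relative Novikov chain. Truncating this chain shows that the ends of $e$ are joined by a path made of vertical edges, sinks, and ordinary edges strictly higher than $e$. Likewise they are joined by such a path with ordinary edges strictly lower than $e$. Choose these paths equivariantly, and choose $m$ so that all their edges have height within $m$ of $h(e)$.

Let $W(i,j)\subseteq N\backslash Y$ consist of all vertices and vertical edges, the ordinary edges with $i\le h\le j$, the sinks with $i-m\le h\le j+m$, and the 2-cells whose boundary is among these. The vertical edges form finitely many lines in $N\backslash Y$, so $W(i,j)$ is connected when $j-i$ is large. Fix a large $n$. Let $A$, $B^-$ and $B^+$ be the images in $N$ of the fundamental groups of $W(0,n)$, $W(0,n-1)$ and $W(1,n)$.

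Every cell lies in $W(k,k+n)$ for $k$ in a non-empty interval. Hence $H\backslash Y$ is homotopy equivalent to the space obtained from $W(0,n)$ by attaching a cylinder between $W(0,n-1)$ and $W(1,n)$. Therefore $H=\langle A,t\mid tB^-t^{-1}=B^+\rangle$. The edges of $W(0,n)$ outside $W(1,n)$ are $\beta'$ sinks and the ordinary edges of height $0$. The latter can be replaced by the paths chosen above. So $A$ is generated by $B^+$ and $\beta'$ further elements $a_1,\dots,a_{\beta'}$. The same holds for $B^-$.

\emph{Step 2: freeness.} Let $K=\cD(N)((t))$. The crossed homomorphisms $d\colon H\to K$ form a right $K$-space of dimension $\beta'+1$. Those with $d(t)=0$ form a subspace of dimension at least $\beta'$. They are determined by their restrictions to $A$, and they satisfy $d(tbt^{-1})=t\,d(b)$ for $b\in B^-$.

Expand $d|_A=\sum d_kt^k$, where each $d_k\colon A\to\cD(N)$ is a crossed homomorphism. The last relation shows that the lowest non-zero $d_k$ vanishes on $B^+$. The lowest terms of a $K$-space of dimension $\beta'$ span a $\cD(N)$-space of dimension $\beta'$. Hence there are crossed homomorphisms $\partial_j\colon A\to\cD(N)$ that vanish on $B^+$ and satisfy $\partial_j(a_k)=\delta_{jk}$.

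Consider the connected graph with vertex set $A/B^+$ and an edge $(x,k)$ from $xB^+$ to $xa_kB^+$ for each $x\in A$ and each $k$. Along this edge $\partial_j$ increases by $\delta_{jk}x$. An embedded cycle would therefore give a linear relation in $\Q A$ between distinct elements of $A$. So the graph is a tree, and $A=B^+*F^+$. Series in $t^{-1}$ give the statement for $B^-$.
\end{proof}

Now let $G$ be hyperbolic and special, and suppose that it splits as in Proposition \ref{split}. Let $T$ be the Bass--Serre tree with its natural orientation. The stabilizers of two distinct outgoing edges at a vertex intersect trivially, and the same holds for incoming edges. So the fixed set of a non-trivial elliptic element is a directed path. Call a line $\ell\subseteq T$ \emph{peripheral} if its pointwise stabilizer $Q_\ell$ is non-trivial. We call $Q_\ell$ its \emph{fibre}, and write $P_\ell$ for its setwise stabilizer.

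\begin{lem}\label{lines}
After passing to a finite index subgroup, with a splitting of the same kind, we may assume the following.
\begin{enumerate}
\item[(a)] Every path of length two with non-trivial stabilizer lies on a peripheral line $\ell$, and its stabilizer is $Q_\ell$.
\item[(b)] There are finitely many orbits of peripheral lines, and each $P_\ell$ is fibred, with kernel $Q_\ell$.
\item[(c)] Each vertex or edge group is the free product of a free group and the fibres of representatives of the peripheral lines through that vertex or edge.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa_k$ be the sum of $2\,\mathrm{rk}(G_p)-1$ over representatives $p$ of the orbits of directed paths of length $k$ with $G_p\ne1$. Apply the Kurosh theorem in the terminal vertex group of $p$. It shows that $G_p$ is the free product of a free group and the stabilizers of representatives of the forward extensions of $p$ by one edge.

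By Grushko's theorem and induction, $\kappa_k$ is finite and $\kappa_{k+1}\le\kappa_k$. Equality forces every such $p$ to have a forward extension with the same stabilizer. The same applies to backward extensions. The sequence $\kappa_k$ is eventually constant. So, for some $k$, every path $p$ of length at least $k$ with $G_p\neq1$ lies on a unique peripheral line, whose fibre is $G_p$. There are finitely many orbits of such paths of length $k$, so $P_\ell$ acts cocompactly on $\ell$. This gives (b).

Pass to the subgroup in which the exponent sum of $t$ is divisible by $k$, and collapse all but one of its $k$ orbits of edges. The new vertex group is an amalgam of $k$ copies of $A$ along free factors. Both new edge groups are free factors of it with free complements. Now (a) holds, and (c) follows from (a) and the Kurosh theorem.
\end{proof}

\begin{lem}\label{relhyp}
The groups $P_\ell$ are quasiconvex, and $G$ is hyperbolic relative to representatives of their conjugacy classes.
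\end{lem}

\begin{proof}
A non-trivial element preserves at most one peripheral line, namely its axis or its fixed set. So the family is malnormal. It remains to construct a coarsely Lipschitz retraction $G\to P_\ell$.

Let $Q$ be a free factor of a finitely generated group $A$. Let $p\colon A\to Q$ record the first syllable, or $1$ if that syllable is not in $Q$. This map is $Q$-equivariant and coarsely Lipschitz, and it is constant along paths that stay far from $Q$. So $p(a)$ is close to the point where any path from $a$ to $Q$ first comes close to $Q$. Consequently, up to bounded error, $p$ does not depend on the complement of $Q$, and it is compatible with passing to a free factor of $A$ containing $Q$.

View $G$ as a tree of cosets of $A$, glued along cosets of $B^\pm$. On the cosets over $\ell$, use these projections to orbits of $Q_\ell$, chosen $P_\ell$-equivariantly. They are compatible across the edges of $\ell$.

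Any other edge at a vertex of $\ell$ has a projection of uniformly bounded diameter. Indeed, suppose that it is outgoing. Compute $p$ from the decomposition $A=B^-*F^-$ in which $B^-\supseteq Q_\ell$ stabilizes the outgoing edge of $\ell$. Then $p$ is constant on every other coset of $B^-$. Incoming edges are treated in the same way. Send everything behind such an edge to a point of its projection. This defines the retraction.
\end{proof}

Call a subgroup \emph{small} if it is generated by a finite set together with finitely many subgroups of fibres.

\begin{lem}\label{small}
Let $H\le G$ be finitely generated, and let $T_H\subseteq T$ be an $H$-invariant subtree with finite quotient. Then the stabilizers in $H$ of the vertices and edges of $T_H$ are small. Moreover, only finitely many $H$-orbits of paths of length two in $T_H$ lie on peripheral lines.
\end{lem}

\begin{proof}
The decomposition $A=B^-*F^-$ gives, for each vertex $v$, a $G_v$-tree $O_v$ with trivial edge stabilizers whose vertices are the outgoing edges at $v$. Let $v\in T_H$. By the Kurosh theorem, $H_v$ is the free product of a free group and the groups $H_e$, where $e$ runs over representatives of the outgoing edges at $v$. Write $H_v=E_v*R_v$, where $E_v$ collects the factors $H_e$ with $e\subseteq T_H$.

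We claim that $\dim\mathrm{Hom}(R_v,\Q)\le\mathrm{rk}(H)$. Work in the graph of groups $H\backslash T_H$, and choose homomorphisms $\alpha_v\colon R_v\to\Q$. Define homomorphisms $a_v\colon H_v\to\Q[[\tau]]$ by
\[
a_v|_{R_v}=\alpha_v,\qquad a_v|_{H_e}=\tau\,a_w|_{H_e}\quad\text{for each edge $e$ from $v$ to $w$}.
\]
These equations determine the coefficients of the $a_v$ recursively. Let the vertex groups act on $\Q((\tau))$ by the translations $a_v$, and let the directed edges act by multiplication by $\tau$. This gives an affine action of $H$ whose linear part does not depend on the $\alpha_v$. Its translation part is a crossed homomorphism, and on $R_v$ it equals $\alpha_v$ times a fixed power of $\tau$. The space of crossed homomorphisms has dimension at most $\mathrm{rk}(H)$ over $\Q((\tau))$, which proves the claim.

Every non-trivial subgroup of $G$ maps onto $\Z$. So only finitely many of the Kurosh factors of $R_v$ are non-trivial, and its free part has finite rank. Thus $H_v$ acts cocompactly on a subtree $Z_v\subseteq O_v$. We may assume that $Z_v$ contains all outgoing edges at $v$ that belong to $T_H$.

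Let $e\subseteq T_H$ be an incoming edge at $v$. The finitely generated group $G_e$ acts cocompactly on a subtree $Z_e\subseteq O_v$, which we take to meet $Z_v$. This subtree contains every vertex with non-trivial stabilizer in $G_e$. By Lemma \ref{meet}, $H_e$ acts cocompactly on $Z_e\cap Z_v$. This proves the last assertion. By Lemma \ref{lines}(a), the vertex stabilizers of this action lie in fibres or are trivial, so $H_e$ is small. Finally, since $H$ is finitely generated, each $H_v$ is generated by a finite set and finitely many of the edge groups of $T_H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
Finite groups need no proof. So we may assume that $G$ is as above. It remains to show that a finitely generated subgroup $H$ is relatively quasiconvex.

By Lemma \ref{lines}(c) we can choose, equivariantly in $v$, cocompact $G_v$-trees $S_v$ with trivial edge stabilizers whose non-trivial vertex stabilizers are the fibres of the lines $\ell\ni v$. Let $z(\ell,v)$ be the vertex fixed by $Q_\ell$. For an edge $e$ at $v$, choose equivariantly a cocompact $G_e$-invariant subtree $S_{e,v}\subseteq S_v$. If $e$ joins $v$ to $w$, then $S_{e,v}$ and $S_{e,w}$ have the same elliptic subgroups. So there is an equivariant quasi-isometry $j_e$ between their vertex sets, with an equivariant quasi-inverse. Both match $z(\ell,v)$ with $z(\ell,w)$ whenever $e\subseteq\ell$.

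Let $e,e'$ be distinct edges at $v$. The group $G_e\cap G_{e'}$ is elliptic in $S_v$. By Lemma \ref{meet} it has boundedly many orbits of edges in $S_{e,v}\cap S_{e',v}$. Hence
\begin{equation}\label{proj}
\text{the projection of $S_{e',v}$ to $S_{e,v}$ has uniformly bounded diameter.}
\end{equation}

Form a graph $\widehat X$ from the disjoint union of the $S_v$ as follows. Identify all the vertices $z(\ell,v)$ with the same $\ell$. Join $x$ to $j_e(x)$ whenever $x\in S_{e,v}$ has trivial stabilizer in $G_e$. The criterion of Section 2 applies to $\widehat X$.

By Lemma \ref{small} we can choose, $H$-equivariantly in $v\in T_H$, cocompact $H_v$-invariant subtrees $Y_v\subseteq S_v$ with two properties. First, $Y_v$ meets $S_{e,v}$ for each $e\subseteq T_H$ at $v$. Second, $Y_v$ contains $z(\ell,v)$ whenever $\ell\cap T_H$ contains $v$ and has at least two edges. Adding finitely many orbits of paths to the union of the $Y_v$ gives a connected $H$-cocompact subgraph $Y\subseteq\widehat X$.

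Define $r\colon\bigsqcup S_v\to Y$ on vertices by three rules.
\begin{itemize}
\item If $v\in T_H$, then $r$ is the nearest point projection $S_v\to Y_v$.
\item If $w\notin T_H$ is joined to $v\in T_H$ by $e$, then project $S_w$ to $S_{e,w}$, cross to $S_{e,v}$, and project to $Y_v$.
\item If $e'\neq e$ is another edge at such a vertex $w$, then send all trees behind $e'$ to one point of $r(S_{e',w})$. This set is uniformly bounded by \eqref{proj}.
\end{itemize}

We check that $r$ is coarsely Lipschitz for the path metric of $Y$. This is clear on each $S_v$ and across edges outside $T_H$. Let $e\subseteq T_H$ join $v$ to $w$. By Lemma \ref{meet}, the trees $Y_v\cap S_{e,v}$ and $Y_w\cap S_{e,w}$ are $H_e$-cocompact. So they correspond under $j_e$ up to bounded distance, and corresponding points are boundedly close in $Y$. Quasi-isometries of trees commute with nearest point projections up to bounded error. Thus $r(x)$ and $r(j_ex)$ are boundedly close in $Y$. The bound is uniform because $H\backslash T_H$ is finite.

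Finally, fix a peripheral line $\ell$. If $\ell\cap T_H$ has at least two edges, then $r$ fixes $z(\ell,v)$ for all $v\in\ell\cap T_H$. Otherwise $\ell\cap T_H$ has at most two vertices. In both cases the last two rules change $r(z(\ell,v))$ by a bounded total amount as $v$ moves along $\ell$ away from $T_H$. So $r$ induces a coarsely Lipschitz map $\widehat X\to Y$ that moves the points of $Y$ a bounded distance. Hence $Y$ is quasi-isometrically embedded.
\end{proof}

\begin{pro}\label{sep}
Let $G$ be hyperbolic and virtually compact special, and hyperbolic relative to subgroup separable subgroups. Then every finitely generated relatively quasiconvex subgroup $H$ is separable.
\end{pro}

\begin{proof}
The group $H$ is hyperbolic relative to finitely many of its infinite intersections with conjugates of peripheral subgroups \cite[Theorem 9.1]{Hr}. These intersections are finitely generated \cite[Proposition 2.29]{Os}. We use induction on the number of them that have infinite index in the peripheral subgroup. If there are none, then $H$ is undistorted \cite[Theorem 10.5]{Hr}. So it is quasiconvex, and separable by \cite{HW}.

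Otherwise let $H\cap P$ be one of them. Choose finite index subgroups $P_1\ge P_2\ge\cdots$ of $P$ with intersection $H\cap P$. By \cite[Theorem 1.1]{MP}, for large $n$ the group $H_n=\langle H,P_n\rangle$ is the amalgam $H*_{H\cap P}P_n$ and is relatively quasiconvex, and its parabolic subgroups are conjugate in $H_n$ into $H$ or $P_n$. By induction each such $H_n$ is separable. Normal forms show that $\bigcap H_n=H$.
\end{proof}

\section{Fibred groups}

Throughout this section $G$ is hyperbolic and special, and $\chi\colon G\to\Z$ is an epimorphism with infinite finitely generated kernel $N$. Then $G$ is one-ended, and $N$ is not virtually abelian. We shall show that $G$ is not subgroup separable unless $N$ is a closed surface group.

\subsection{Two obstructions}

\begin{lem}\label{amalgam}
Suppose that $A_1,A_2\le G$ generate their amalgam over $C=A_1\cap A_2$, and that $C$ is quasiconvex. Let $H_i\le A_i$ be finitely generated, with $H_i\cap N$ finitely generated. Suppose that each $H_i$ contains an element with no non-trivial power in $C$, and that some $c\in H_1\cap H_2$ has $\chi(c)\ne0$. Then $G$ is not subgroup separable.
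\end{lem}

\begin{proof}
By (S2), choose $a_i\in H_i$ so that $C$ and $C_i=a_iCa_i^{-1}$ generate a quasiconvex free product. Let $r_i$ be a retraction of a finite index subgroup of $G$ onto $C*C_i$. Let $A_i'$ and $H_i'$ be the intersections of $A_i$ and $H_i$ with that subgroup. The groups $C$ and $C_i$ are not conjugate in $A_i'$, so $a_i\notin A_i'$.

Let $e$ be the base edge of the Bass--Serre tree of the amalgam, with ends $v_1,v_2$. Then $e$ and $a_ie$ are inequivalent under $A_i'$. Put $s=a_2a_1^{-1}$. By Bass--Serre theory, $L=\langle A_1',A_2',s\rangle$ is the fundamental group of a graph of groups with vertex groups $A_1',A_2'$ and two edges. One edge identifies the copies of $C$, and the other gives $sC_1s^{-1}=C_2$.

Let $\theta\colon A_1'\to\Z$ be $r_1$ followed by the homomorphism that is $0$ on $C$ and $\chi$ on $C_1$. Put $u_1=\chi+\theta/q$ and $u_2=\chi$, where $q$ is a large prime not dividing $\chi(c)$. As $\Sigma(H_1')$ is open, both groups $K_i=\ker(u_i|_{H_i'})$ are finitely generated. The group $L$ acts on $\Q$, with $A_i'$ translating by $u_i$ and $s$ multiplying by $q/(q+1)$. The finitely generated subgroup $K=\langle K_1,K_2,s\rangle$ fixes $0$.

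Put $c_i=a_ica_i^{-1}\in H_i'$. Choose $n\in K_2\setminus C$; this is possible because $K_2\langle c\rangle$ has finite index in $H_2$. We show that $y=c_1nc_1^{-1}$ lies in the closure of $K$ but not in $K$.

Let $U\ge K$ have finite index in $G$. Since $u_2(c)=u_2(c_2)$ and $s\in U$, we have
\[
c^k\in U\iff c_2^k\in U\iff c_1^k\in U.
\]
So $c$ and $c_1$ have the same order in the finite cyclic group $H_1'/(U\cap H_1')$. Hence $c_1=xc^k$ for some $x\in U$ and some $k$. As $c$ normalizes $K_2$, we get $y\in U$.

The group $K$ preserves the subtree $K(e\cup a_1e)$ of the Bass--Serre tree of $L$. This subtree contains $v_1$. It does not contain $c_1e$: otherwise $c_1\in KC$, so $c_1^{-1}(0)\in\Z$, whereas $u_1(c_1)=\chi(c)(1+1/q)\notin\Z$. The element $y$ fixes $c_1v_2$, whose projection to the subtree is $v_1$. If $y$ were in $K$ it would fix $c_1e$, contrary to $n\notin C$.
\end{proof}

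A \emph{flow} is a directed graph $D$ with a free cocompact $G$-action and an integer $\chi$-height, called the \emph{level}, that increases by $1$ along each arrow. Map the vertices of $D$ equivariantly to $G$. Since $\chi$ is Lipschitz, directed paths become uniform quasi-geodesics. Two of them with a common endpoint in $\partial G$ stay boundedly close, level by level, as they approach it. The set $L(D)$ of pairs of endpoints of bi-infinite directed paths is $G$-invariant, and it is closed in the space of pairs of distinct points.

An element $g$ is \emph{periodic in $D$} if a non-trivial directed path runs from some vertex $x$ to $gx$. Let $G'$ have finite index in $G$, and let $u\colon G'\to\Q$ be a homomorphism. Decompose paths in the finite graph $G'\backslash D$ into simple cycles. If $u$ is positive on the periodic elements of $G'$, we see that $u$-heights grow linearly along directed paths. If $u$ is non-negative on them, then $u$-heights drop by at most a constant.

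\begin{lem}\label{test}
Let $D$ be a flow, let $\chi(\gamma)>0$, and suppose that $(\gamma^-,\gamma^+)\notin L(D)$. Then there are a finite index subgroup $G'$ and a homomorphism $u\colon G'\to\Q$ that is positive on all elements of $G'$ periodic in $D$ and vanishes on a non-trivial power of $\gamma$.
\end{lem}

\begin{proof}
Map $D$ equivariantly to the 1-skeleton of $X$, sending arrows to paths of length at most $D_0$. Take $W$ as in (S3), and let $C$ be its stabilizer. There is $n$ such that no directed path crosses both $W$ and $\gamma^kW$ when $|k|\ge n$. Otherwise directed paths would follow arbitrarily long segments of the axis. Translating by powers of $\gamma$ and taking a limit would give $(\gamma^-,\gamma^+)\in L(D)$.

Fix $R>D_0\chi(\gamma^n)$. The elements $g$ with $d(W,gW)\le R$ form finitely many double cosets $CbC$. The translates of $W$ that cross the axis form finitely many $\langle\gamma^n\rangle$-orbits, with representatives $b'W$. By (S1), some normal subgroup $M$ of finite index misses all those of the sets $CbC\langle\gamma^n\rangle$ and $\langle\gamma^n\rangle b'C$ that do not contain $1$. Put $G'=M\langle\gamma^n\rangle$. Then the only members of $G'W$ that cross the axis are the $\gamma^{nk}W$. Moreover, any two distinct members at distance at most $R$ form a translate of a pair $(W,\gamma^{nk}W)$.

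Co-orient $G'W$ invariantly, and let $w(g)$ be the signed number of its members separating a base vertex from its image under $g$. This is a homomorphism $G'\to\Z$, and we may assume that $w(\gamma^n)=1$. Distinct members of $G'W$ crossed by one directed path are more than $R$ apart. Applying this to high powers of a periodic element $g$ gives $|w(g)|\le D_0\chi(g)/R$. So $u=\chi-\chi(\gamma^n)w$ has the required properties.
\end{proof}

\subsection{Cut points}

Fix $t$ with $\chi(t)=1$. Let $\Gamma$ be the Cayley graph of $G$ with respect to $t$ and finitely many non-trivial generators of $N$. Call the $t$-edges vertical and the others horizontal. The level of a vertex $g$ is $\chi(g)$. Let $f\colon\Gamma\to\Gamma$ be an equivariant map that sends $g$ to $gt$, vertical edges to vertical edges, and horizontal edges to horizontal paths.

For $z\in\Gamma$, the sequence $f^nz$ is a uniform quasi-geodesic. Call its limit $\pi(z)$. The map $\pi\colon\Gamma\to\partial G$ is continuous, equivariant and constant on vertical edges, and $\pi f=\pi$. By the Morse lemma, $(z\cdot\pi(z))_1$ is at least the level of $z$ minus a constant.

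Put $\Omega=\pi(\Gamma)$. Since $\chi\to\infty$ along rays to points of $\Omega$, no non-trivial element of $N$ fixes a point of $\Omega$. An \emph{$n$-cell} is the image under $\pi$ of a horizontal edge of level $n$. The diameters of $n$-cells tend to $0$ uniformly as $n\to\infty$.

A path is \emph{admissible} if it lies in $\pi(\Delta)$ for a finite connected subgraph $\Delta$. For all large $n$, the set $\pi(\Delta)$ is covered by finitely many $n$-cells. For $a,b\in\Omega$, let $[a,b]$ be the intersection of all admissible paths from $a$ to $b$. A \emph{cut point} is a point of some $[a,b]$ other than $a$ and $b$.

\begin{pro}\label{cut}
If $\Omega$ has a cut point, then $N$ is a non-trivial free product or a closed surface group.
\end{pro}

\begin{proof}
The set $[a,b]$ is a compact subset of any admissible arc from $a$ to $b$, and $[a,b]\subseteq[a,c]\cup[c,b]$ for all $c$. If $y\in[a,b]$, then $[a,b]=[a,y]\cup[y,b]$ and $[a,y]\cap[y,b]=\{y\}$. So $[a,b]$ is linearly ordered, and $[a,b]\cap[a,c]$ is an initial segment of it.

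\emph{Step 1: a cut point $\xi$ lies between two of its $N$-translates.} Let $\xi\in[a,b]\setminus\{a,b\}$. Let $U$ be the set of points joined to $a$ by an admissible path that misses $\xi$. A cell of high level containing $a$ lies in $U$. Its two ends have the form $p$ and $gp$ with $1\ne g\in N$. If $g\xi\notin U$, then $\xi\in[gp,g\xi]$, so $g^{-1}\xi\in[p,\xi]\setminus\{\xi\}\subseteq U$. Thus $U$ contains an $N$-translate of $\xi$. The same holds on the side of $b$. Hence $\xi\in[g_1\xi,g_2\xi]$ for some non-trivial $g_1,g_2\in N$.

\emph{Step 2: finite intervals.} Suppose that $[\xi,s\xi]$ is finite for each generator $s$ of $N$. Join two points of $N\xi$ by an edge if no other point of $N\xi$ lies between them. The resulting graph is connected, and $N$ acts freely and transitively on its vertices. By Step 1 every vertex is a cut vertex. So $N$ acts on the tree of blocks and cut vertices with trivial edge stabilizers and no fixed point. Hence $N$ is a free product.

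\emph{Step 3: infinite intervals.} Otherwise, let $\nu_n(Y)$ be the least number of $n$-cells covering a set $Y$, and put $\lambda_n=\max_s\nu_n([\xi,s\xi])$. Then $\lambda_n\to\infty$. Fix a non-principal ultrafilter $\omega$ and put $\mu(Y)=\lim_\omega\nu_n(Y)/\lambda_n$.

The function $\mu$ is $N$-invariant, monotone and subadditive. It is additive on disjoint compact sets, because cells shrink. Also $\mu[a,b]=\mu[a,y]+\mu[y,b]$ for $y\in[a,b]$. Indeed, a cell meets $[a,b]$ in a convex set. So at most two cells of a minimal cover contain $y$, and each of the others meets only one side of $y$.

Put $d(a,b)=\mu[a,b]$ for $a,b\in N\xi$. The sets $[a,b]\cap[a,c]$ and $[a,b]\cap[b,c]$ cover $[a,b]$. They are either disjoint or of the form $[a,y]$ and $[y,b]$. Therefore the Gromov product of $b$ and $c$ at $a$ equals $\mu([a,b]\cap[a,c])$. Since initial segments are nested, $d$ is a $0$-hyperbolic pseudo-metric. It spans an $\R$-tree with an isometric $N$-action, and $d(\xi,s\xi)=1$ for some generator $s$.

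Arc stabilizers are trivial. Suppose that $1\ne g\in N$ fixes an arc in the segment from $a$ to $b$, where $a,b\in N\xi$. The compact set $[a,b]$ misses $g^\pm$. So for large $k$ it is disjoint from $[a',b']$, where $a'=g^ka$ and $b'=g^kb$. Both intervals then lie in $[a,a']\cup[b,b']$, and both lie in $[a,b']\cup[b,a']$. Hence
\[
d(a,b)+d(a',b')\le\min\{d(a,a')+d(b,b'),\ d(a,b')+d(b,a')\}.
\]
This is impossible for two segments of a tree that share an arc.

There is no global fixed point $z$. If there were, all translates of $\xi$ would be equidistant from $z$. By Step 1, $\xi$ would coincide in the tree with $g_1\xi$ or $g_2\xi$. Then $g_1$ or $g_2$ would fix the segment from $z$ to $\xi$. So $\xi=z$, contrary to $d(\xi,s\xi)=1$.

A finitely generated torsion-free group with such an action is virtually abelian or splits over a trivial or cyclic subgroup \cite[Section 5]{Gu}. So we may assume that $N$ is freely indecomposable and splits over $\Z$. The group $N$ is torsion-free and CSA, and its abelian subgroups are cyclic. By \cite[Theorem 9.5]{GL} it has an $\mathrm{Aut}(N)$-invariant JSJ tree over cyclic subgroups, whose non-abelian flexible vertex groups are surface groups. If this tree had an edge, then a power of $t$ would preserve the conjugacy class of an edge group, and $G$ would contain $\Z^2$. So $N$ itself is flexible, and it is a closed surface group.
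\end{proof}

\begin{lem}\label{avoid}
Suppose that $\Omega$ has no cut point. Let $Q\le G$ be quasiconvex, and let $\gamma$ have no non-trivial power in $Q$. Then there are subgroups $H\le A$ such that $A$ is quasiconvex, $A\cap\langle\gamma\rangle=1$, $H$ is finitely generated, $H\cap Q$ has finite index in $Q$, and $\chi|_H\in\Sigma(H)$.
\end{lem}

\begin{proof}
Let $\delta$ be a hyperbolicity constant for Gromov products on $\Gamma\cup\partial G$.

\emph{Step 1: detours.} Put $s_1=1$ and fix $s_2\in N\setminus\{1\}$. As $\pi(s_1)\ne\pi(s_2)$, there is $\kappa_0$ such that every $\eta\in\partial G$ satisfies $(\pi(s_i)\cdot\eta)_1\le\kappa_0$ for some $i$. Put $\kappa=\kappa_0+1+\delta$. Consider the finitely many pairs $a=s_i$, $b=xs_j$, where $x$ is a generator of $G$ or its inverse. Call $\eta$ \emph{allowed} for $(a,b)$ if $(\pi(a)\cdot\eta)_1$ and $(\pi(b)\cdot\eta)_1$ are at most $\kappa$.

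The allowed points have compact closure, which misses $\pi(a)$ and $\pi(b)$. Each point of the closure is missed by an admissible path from $\pi(a)$ to $\pi(b)$. By compactness there are finitely many such paths and a constant $\kappa_1$ with this property: for each allowed $\eta$, all points of one of the paths have Gromov product at most $\kappa_1$ with $\eta$.

Let $\alpha\subseteq\pi(\Delta)$ be one of these paths, with $a,b\in\Delta$. Use $f$ to push $\Delta$ to a high level $K$, and consider the edges of the image whose cells meet $\alpha$. As $\alpha$ is connected, these edges contain a chain, from near $at^K$ to near $bt^K$, in which consecutive cells intersect. Consecutive edges are at a distance bounded independently of $K$, because they meet two rays from $\Delta$ to one boundary point. Joining them up, we obtain constants $D,\kappa_2$ with the following property.

\begin{quote}
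For all large $K$ and all allowed $\eta$, there is an edge path from $at^K$ to $bt^K$ whose vertices $y$ satisfy $\chi(y)\ge K-D$ and $(y\cdot\eta)_1\le\kappa_2$.
\end{quote}

Call these paths \emph{detours}. Fix $K\ge D+2\kappa_2+2\delta+2$ large enough. Only finitely many detours occur. Add to them, for each pair $(a,b)$, one path from $at^K$ to $bt^K$ of level at least $K-D$. Choose $\rho$ so that all these paths lie in the ball of radius $\rho$ about $1$.

\emph{Step 2: sparse walls.} Take a hyperplane $W$ for $\gamma$ as in (S3), and map $\Gamma$ equivariantly to the 1-skeleton of $X$. Identify $W$ with the set of ends of the edges of $\Gamma$ whose image crosses it. This set is quasiconvex. Its limit set $\Lambda W$ is non-empty because $G$ is one-ended. For any two points $p,\eta\in W\cup\Lambda W$, the product $(p\cdot\eta)_g$ is at least $d(g,W)$ minus a constant.

So we can choose $R_1$ with the following two properties whenever $d(g,W)\ge R_1$. Any two points of $\Lambda W$ have Gromov product greater than $\kappa$ at $g$. And if $\eta\in\Lambda W$ and $(y\cdot\eta)_g\le\kappa_2$, then
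\begin{equation}\label{away}
d(y,W)\ge d(g,W)+d(g,y)-2\kappa_2-2\delta.
\end{equation}

Choose $R>3(R_1+\rho+1)$, and also larger than $R_1$ plus the lengths of a finite generating set of $Q$. The sets $\gamma^kW$ converge to $\gamma^+$, which is not a limit point of $Q$. So we may replace $W$ by $\gamma^kW$ and assume that $d(W,Q)\ge R$. By separability of double cosets, there is a normal subgroup $M$ of finite index such that the members of $\cW=MW$ are at distance at least $R$ from each other and from $Q$.

\emph{Step 3: pushing up.} Call a vertex \emph{safe} if it is at distance at least $R_1$ from every member of $\cW$. Call it \emph{near} if it is within $R/3$ of some member, which is then unique. We define an $M$-equivariant map $F$ from the subgraph spanned by the safe vertices to itself, by making choices on orbit representatives.

For a safe near vertex $g$, choose a limit point $\eta_g$ of the nearby member. Choose $i$ with $(\pi(gs_i)\cdot\eta_g)_g\le\kappa_0$, and put $F(g)=gs_it^K$. For other safe vertices put $F(g)=gt^K$.

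Let $g,g'$ be adjacent safe vertices. If both are near, they are near the same member, and $g^{-1}\eta_g$ is allowed for the corresponding pair $(a,b)$. Send the edge to the $g$-translate of the detour. By \eqref{away}, this path is at least as far from that member as $g$ is. It is far from the other members by the choice of $R$. If one of $g,g'$ is not near, use the translate of the added path, which is safe by the choice of $R$. In all cases $F$ raises minimal levels.

Let $Z$ be the component of the safe subgraph that contains $1$. It contains $Q$ and $F(1)$, so $F(Z)\subseteq Z$. Its stabilizer $H$ in $M$ acts freely and cocompactly on it and contains $Q\cap M$. By Lemma \ref{push}, $\chi|_H\in\Sigma(H)$.

Let $A$ be the stabilizer in $M$ of the component of $X\setminus\bigcup\cW$ containing the base vertex. This component is convex and $A$-cocompact, so $A$ is quasiconvex. No edge of $Z$ crosses a member of $\cW$, so $H\le A$. Since $W$ separates $\gamma^-$ from $\gamma^+$, we have $A\cap\langle\gamma\rangle=1$.
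\end{proof}

\begin{pro}\label{nocut}
If $\Omega$ has no cut point, then $G$ is not subgroup separable.
\end{pro}

\begin{proof}
Suppose that it is. By (S2), choose a basis $c,g_1,g_2$ of a quasiconvex free subgroup with $\chi(c)\ne0$. Apply Lemma \ref{avoid} with $Q=\langle c,g_i\rangle$ and $\gamma=g_{3-i}$ to obtain $H_i\le A_i$ for $i=1,2$. By \eqref{sym}, $H_i\cap N$ is finitely generated. By (S2) we may pass to finite index subgroups and assume that $A_1$ and $A_2$ generate their amalgam over the quasiconvex subgroup $C=A_1\cap A_2$. A power of $c$ lies in $H_1\cap H_2$. A power of $g_i$ lies in $H_i$, while no non-trivial power of $g_i$ lies in $C$. This contradicts Lemma \ref{amalgam}.
\end{proof}

\subsection{Free products}

Assume now that $N$ is a non-trivial free product, and let $\varphi$ be the automorphism of $N$ induced by $t$. We shall freely replace $G$ by $\chi^{-1}(m\Z)$, and hence $\varphi$ by a power.

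A \emph{free factor system} is a set of conjugacy classes $[N_1],\dots,[N_k]$ of non-trivial subgroups with $N=N_1*\cdots*N_k*F$ and $F$ free. It is \emph{proper} if it differs from $\{[N]\}$. Chains of such systems have bounded length, and the Grushko system is proper and $\varphi$-invariant. So we may assume that $\varphi$ preserves a proper system $\cF$ that is maximal among the proper systems invariant under some power of $\varphi$.

By \cite{BH} and \cite[Section 8]{FM}, each of $\varphi^{\pm1}$ has a train track representative $f_\pm\colon S^\pm\to S^\pm$. Here $S^\pm$ is a minimal $N$-tree with trivial edge stabilizers, whose non-trivial vertex stabilizers are the members of $\cF$. The map $f_\pm$ is $\varphi^{\pm1}$-equivariant and sends vertices to vertices. All its iterates are injective on edges. Its transition matrix is irreducible, with Perron--Frobenius eigenvalue $\lambda_\pm\ge1$, and it stretches each edge by $\lambda_\pm$ in a suitable metric. A path is \emph{legal} if all iterates are injective on it.

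Suppose that $\lambda_+=1$ or $\lambda_-=1$. Then the corresponding map is an automorphism of the tree, so $G$ acts on the tree. After passing to a power and collapsing, $G$ preserves a one-edge free splitting of $N$, whose vertex groups are non-trivial. The stabilizers in $G$ of two adjacent vertices are fibred. They generate their amalgam over an infinite cyclic group on which $\chi$ is injective. So $G$ is not subgroup separable, by Lemma \ref{amalgam}. From now on we assume that $\lambda_\pm>1$.

The $G$-space $G\times_NS^\pm$ is a disjoint union of trees $S_n^\pm$ indexed by the level $n\in\Z$. The train track map induces a $G$-equivariant map $f_\pm\colon S^\pm_n\to S^\pm_{n\pm1}$. Edges have trivial stabilizers, so we can map them equivariantly to $G$. Edges of the same level that are boundedly close in $G$ are then boundedly close in the tree.

Blow up each vertex with non-trivial stabilizer to a Cayley graph of that stabilizer. Lift $f_\pm$ to an equivariant map $\tilde f_\pm$ that sends vertices to vertices and edges to paths, so that the image of an old edge $e$ projects to $f_\pm(e)$ without backtracking. Join each vertex $z$ to $\tilde f_\pm(z)$ by a vertical edge. This gives a connected graph $\Gamma_\pm$ with a free cocompact $G$-action, and $\tilde f_\pm$ extends to it by sending vertical edges to vertical edges.

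Define a flow $D_+$ as follows. Its vertices are the vertices and non-vertical edges of $\Gamma_+$. There is an arrow from $\sigma$ to each vertex and edge of $\tilde f_+(\sigma)$. Define $D_-$ in the same way, but with the arrows reversed. Let $D^\tp_\pm$ be the part spanned by the old edges, and $D^\lw_\pm$ the part spanned by the rest. The map $\tilde f_\pm$ preserves the low part, so every periodic element is periodic in one of the two parts.

\begin{lem}\label{cone}
Let $G'$ have finite index in $G$, and let $u\colon G'\to\Q$ be a homomorphism.
\begin{enumerate}
\item[(a)] If $u$ is positive on the periodic elements of $D_\pm$, then $\pm u\in\Sigma(G')$.
\item[(b)] Suppose that $u$ is positive on the periodic elements of $D_+^\lw$, is non-negative on those of $D_+^\tp$, and vanishes on one of the latter. Then $u\notin\Sigma(G')$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), apply Lemma \ref{push} to a high power of $\tilde f_\pm$.

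For (b), take an edge $e\subseteq S_0^+$ and $\gamma\in G'$ with $u(\gamma)=0$ and $\gamma e\subseteq f_+^m(e)$. Let $a,b$ be the ends of $e$ in $\Gamma_+$. The $u$-heights of $\tilde f_+^ka$ and $\tilde f_+^kb$ tend to infinity. If $u\in\Sigma(G')$, then for large $k$ these two vertices are joined by a path of very large $u$-height.

Use $\tilde f_+$ to push every cell of this path to a common level $jm$. Heights drop by at most a constant. The result projects to a path in the tree $S^+_{jm}$ between the ends of the embedded path $f_+^{jm}(e)$. It must therefore cross $\gamma^je$. But $\gamma^je$ has the same $u$-height as $e$, a contradiction.
\end{proof}

\begin{lem}\label{equal}
If $G$ is subgroup separable, then $L(D_+^\tp)=L(D_-^\tp)$.
\end{lem}

\begin{proof}
Put $L=L(D^\tp_+)$, $L_1=L(D_-^\tp)$ and $L_2=L(D^\lw_+)\cup L(D_-^\lw)$. By symmetry it suffices to rule out $L\not\subseteq L_1$.

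First we show that $L\not\subseteq L_2$. A bi-infinite path in $D_\pm^\lw$ lies over a bi-infinite orbit of vertices, which is periodic modulo $G$. If these vertices have trivial stabilizers, the path is one of countably many. Otherwise they have a common stabilizer $N_v$. A path in $D_+^\tp$ with the same endpoints then stays boundedly close, in the trees $S_n^+$, to the vertices fixed by $N_v$. Now every point of an edge $e$ determines a forward orbit, and hence a member of $L$. The orbits of distinct points of $e$ diverge in the trees. So only countably many points of $e$ give members of $L_2$.

Suppose that also $L\not\subseteq L_1$. Since $L_i$ is closed, there is a finite directed path $\omega_i$ in $D_+^\tp$ that has no bi-infinite extension with endpoints in $L_i$. The graph $G\backslash D_+^\tp$ is strongly connected, so it has a cycle containing both $\omega_1$ and $\omega_2$. This cycle gives an element $\gamma$, periodic in $D_+^\tp$, with $(\gamma^-,\gamma^+)\notin L_1\cup L_2$.

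Apply Lemma \ref{test} to $\gamma$ and the flow $D_-^\tp\sqcup D_-^\lw\sqcup D_+^\lw$, and put $u_s=(1-s)\chi+su$. For $0\le s\le1$, this is positive on the periodic elements of that flow. Let $s$ be the first parameter at which $u_s$ vanishes on a simple cycle of $G'\backslash D_+^\tp$. It is rational and lies in $(0,1]$. By Lemma \ref{cone}, $-u_s\in\Sigma(G')$ and $u_s\notin\Sigma(G')$. This contradicts \eqref{sym}.
\end{proof}

\begin{pro}\label{freeprod}
If $N$ is a non-trivial free product, then $G$ is not subgroup separable.
\end{pro}

\begin{proof}
Suppose that it is. Then $\lambda_\pm>1$, and Lemma \ref{equal} applies.

\emph{Case 1: $\cF$ is empty.} Then $N$ is free and $\varphi$ is fully irreducible. It is not induced by a surface homeomorphism, since $G$ contains no $\Z^2$. By \cite[Corollary 3]{HM}, one of the two limit trees of $\varphi$ is not geometric. After possibly replacing $\chi$ by $-\chi$ and passing to a power, we can therefore choose $f_+$ with no periodic Nielsen paths \cite[Section 3]{HM}.

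We claim that a bi-infinite $f_+$-orbit of points is determined by its pair of endpoints. Suppose that distinct orbits $(z_n)$ and $(z'_n)$ stay boundedly close. Then $z_n\ne z_n'$ for all sufficiently negative $n$. For these $n$ the segment $[z_n,z_n']$ is not legal, since legal paths expand.

Choose directed paths of edges $e_n\ni z_n$ and $e_n'\ni z_n'$. There are such indices $m<n$ and an element $g$ with $(e_n,e_n')=g(e_m,e_m')$. The map $F=g^{-1}f_+^{n-m}$ has fixed points $p\in e_m$ and $p'\in e_m'$. There are no periodic Nielsen paths, so $p=p'$. Then either $e_m=e_m'$, or $p$ is a common vertex of the two edges and $F$ fixes both of their directions at $p$. In both cases $[z_m,z_m']$ is legal. This contradiction proves the claim.

Fix an edge $\epsilon\subseteq S_0^-$ and a directed ray of $D^\tp_-$ starting at $\epsilon$, with endpoint $x$. For $\zeta\in\epsilon$ put $y(\zeta)=\lim_k f_-^k\zeta\in\partial G$. This depends continuously on $\zeta$. It is injective, because the orbits of distinct points of $\epsilon$ diverge.

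By Lemma \ref{equal} and the claim, there is a unique $f_+$-orbit $(z_n(\zeta))$ with endpoints $(y(\zeta),x)$. By uniqueness and compactness it depends continuously on $\zeta$. But each edge contains at most one point whose forward orbit converges to $x$. So each $z_n(\zeta)$ takes countably many values, and is therefore constant. Hence $y$ is constant, a contradiction.

\emph{Case 2: $\cF$ is not empty.} Say that two adjacent edges form a \emph{taken turn} if both lie in $f_+^k(e)$ for some edge $e$ and some $k$. Taken turns generate a $G$-invariant equivalence relation on edges. Its classes are unbounded subtrees, and $f_+$ maps each class into a class.

Some non-trivial element of a vertex stabilizer $N_v$ preserves a class. Suppose not. Then $N$ acts with trivial edge stabilizers on the incidence tree of the classes and vertices of $S_0^+$. The stabilizer of a class is cocompact on it, and hence non-trivial. So $\cF$ and the stabilizers of classes form a proper free factor system that is strictly larger than $\cF$. The automorphism $\varphi$ carries this system into itself, and so preserves it, because chains are bounded. This contradicts the maximality of $\cF$.

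So there are $1\ne n\in N_v$ and edges $\delta_0,\dots,\delta_m=n\delta_0$ at $v$ such that consecutive ones form taken turns. Replace each $\delta_j$ by the first edge of $f_+^k(\delta_j)$, for large $k$. The ray in $D^\tp_+$ formed by the first edges of the further images of $\delta_j$ is then periodic. It converges to $\gamma_j^+$, where $\gamma_j$ normalizes $N_v$ and $\chi(\gamma_j)>0$. We have $\gamma_m^+=n\gamma_0^+\ne\gamma_0^+$. After renumbering, there is thus a taken turn $\{\delta_1,\delta_2\}$ with $\gamma_1^+\ne\gamma_2^+$.

Let $e$ be an edge with $\delta_1,\delta_2\subseteq f_+^k(e)$. Uncountably many backward rays of $D^\tp_+$ end at $e$. Since iterates of $f_+$ are injective on edges, two of these rays that differ at one level differ at all lower levels. So only boundedly many share an endpoint. Hence there are uncountably many $y$ such that $(y,\gamma_1^+)$ and $(y,\gamma_2^+)$ both lie in $L(D_+^\tp)=L(D_-^\tp)$.

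Rescale the trees $S_n^-$ so that $f_-$ preserves the lengths of edges. Let $T_-$ be their limit as $n\to-\infty$. It is an $\R$-tree on which $G$ acts by similarities, and every edge embeds in it. The vertices fixed by $N_v$ map to a point $\bar v$, which is fixed by $\gamma_1$ and $\gamma_2$. For $1\ne g\in N_v$, the equality $d(z,gz)=2d(z,\bar v)$ holds in $T_-$, because its analogue holds in each $S_n^-$. So $g$ fixes no direction at $\bar v$.

For $y$ as above, take paths $(\epsilon^i_n)$ in $D_-^\tp$ from $y$ to $\gamma_i^+$, where $i=1,2$. Each determines an $f_-$-orbit of points $z^i_n\in\epsilon_n^i$. The two orbits are boundedly close as $n\to-\infty$, so they define the same point $\bar y\in T_-$. Each edge contains at most one point mapping to $\bar v$, so only countably many $y$ give $\bar y=\bar v$. Choose $y$ with $\bar y\ne\bar v$.

As $n\to+\infty$, the edges $\epsilon^i_n$ follow the axis of $\gamma_i$. Hence the points $\gamma_i^{-j}\bar y$, for $j\ge0$, lie in the images of finitely many edges. These images meet only finitely many directions at $\bar v$. So the direction of $\bar y$ at $\bar v$ is fixed by positive powers $\gamma_1^a$ and $\gamma_2^b$, which we can choose with the same value of $\chi$. Then $\gamma_1^a\gamma_2^{-b}$ lies in $N_v$ and fixes a direction, so it is trivial. This gives $\gamma_1^+=\gamma_2^+$, a contradiction.
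\end{proof}

\section{Manifolds}

We can now identify the subgroup separable groups. Subgroup separability passes to subgroups and to finite extensions.

\begin{proof}[Proof of Theorem \ref{fibred}]
Closed hyperbolic 3-manifold groups are subgroup separable \cite{A2}. Conversely, let $G$ be subgroup separable. We may assume that $G$ is special and fibred, with kernel $N$. By Proposition \ref{nocut}, $\Omega$ has a cut point. By Propositions \ref{cut} and \ref{freeprod}, $N$ is a closed surface group. So $G$ is the fundamental group of a surface bundle over the circle. It contains no $\Z^2$, so the bundle is hyperbolic by Thurston's theorem \cite{Th}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A quasiconvex subgroup of $G$ is hyperbolic and virtually compact special. So (i) implies (ii), by Theorem \ref{fibred}.

Assume (ii), and take $G_0$ as in Theorem \ref{tame}; by construction it is torsion-free. Its peripheral subgroups are virtually closed hyperbolic 3-manifold groups. By Mostow rigidity, a torsion-free group of this kind is itself a closed hyperbolic 3-manifold group. This gives (iii).

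Finally, (iii) implies (i), by Proposition \ref{sep} and the subgroup separability of closed hyperbolic 3-manifold groups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lqc}]
The peripheral family in (iii) must be empty. Relative quasiconvexity is then quasiconvexity, and local quasiconvexity is unaffected by passing between a group and a finite index subgroup.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{A1} I. Agol, Criteria for virtual fibering, J. Topol. 1 (2008).
\bibitem{A2} I. Agol, The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013).
\bibitem{BH} M. Bestvina, M. Handel, Train tracks and automorphisms of free groups, Ann. of Math. 135 (1992).
\bibitem{BNS} R. Bieri, W. Neumann, R. Strebel, A geometric invariant of discrete groups, Invent. Math. 90 (1987).
\bibitem{Bo1} B. Bowditch, Treelike structures arising from continua and convergence groups, Mem. Amer. Math. Soc. 139 (1999).
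\bibitem{Bo2} B. Bowditch, Relatively hyperbolic groups, Internat. J. Algebra Comput. 22 (2012).
\bibitem{CZ} S. C. Chagas, P. A. Zalesskii, Hyperbolic 3-manifolds groups are subgroup conjugacy separable, arXiv:1605.08981.
\bibitem{DKL} S. Dowdall, I. Kapovich, C. Leininger, McMullen polynomials and Lipschitz flows for free-by-cyclic groups, J. Eur. Math. Soc. 19 (2017).
\bibitem{FH} M. Feighn, M. Handel, Mapping tori of free group automorphisms are coherent, Ann. of Math. 149 (1999).
\bibitem{FM} S. Francaviglia, A. Martino, Stretching factors, metrics and train tracks for free products, Illinois J. Math. 59 (2015).
\bibitem{Gi} R. Gitik, Ping-pong on negatively curved groups, J. Algebra 217 (1999).
\bibitem{Gu} V. Guirardel, Actions of finitely generated groups on $\R$-trees, Ann. Inst. Fourier 58 (2008).
\bibitem{GL} V. Guirardel, G. Levitt, JSJ decompositions of groups, Ast\'erisque 395 (2017).
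\bibitem{HaW} M. Hagen, D. Wise, Cubulating hyperbolic free-by-cyclic groups: the general case, Geom. Funct. Anal. 25 (2015).
\bibitem{Ha} F. Haglund, Isometries of CAT(0) cube complexes are semi-simple, Ann. Math. Qu\'e. 47 (2023).
\bibitem{HW} F. Haglund, D. Wise, Special cube complexes, Geom. Funct. Anal. 17 (2008).
\bibitem{HM} M. Handel, L. Mosher, Parageometric outer automorphisms of free groups, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{Hr} G. C. Hruska, Relative hyperbolicity and relative quasiconvexity for countable groups, Algebr. Geom. Topol. 10 (2010).
\bibitem{Ki} D. Kielak, Residually finite rationally solvable groups and virtual fibring, J. Amer. Math. Soc. 33 (2020).
\bibitem{KL} D. Kielak, M. Linton, Virtually free-by-cyclic groups, Geom. Funct. Anal. 34 (2024).
\bibitem{Ku} M. Kudlinska, On subgroup separability of free-by-cyclic and deficiency 1 groups, arXiv:2211.05752.
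\bibitem{LNW} I. Leary, G. Niblo, D. Wise, Some free-by-cyclic groups, in: Groups St Andrews 1997 in Bath, II, Cambridge Univ. Press, 1999.
\bibitem{Li} M. Linton, The geometry of subgroups of mapping tori of free groups, arXiv:2510.03145.
\bibitem{MS} J. Mackay, A. Sisto, Quasi-hyperbolic planes in relatively hyperbolic groups, Ann. Acad. Sci. Fenn. Math. 45 (2020).
\bibitem{MMP} J. Manning, E. Mart\'inez-Pedroza, Separation of relatively quasiconvex subgroups, Pacific J. Math. 244 (2010).
\bibitem{MP} E. Mart\'inez-Pedroza, Combination of quasiconvex subgroups of relatively hyperbolic groups, Groups Geom. Dyn. 3 (2009).
\bibitem{MPW} E. Mart\'inez-Pedroza, D. Wise, Relative quasiconvexity using fine hyperbolic graphs, Algebr. Geom. Topol. 11 (2011).
\bibitem{Min} A. Minasyan, Separable subsets of GFERF negatively curved groups, J. Algebra 304 (2006).
\bibitem{Mit} M. Mitra, Cannon--Thurston maps for trees of hyperbolic metric spaces, J. Differential Geom. 48 (1998).
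\bibitem{Os} D. Osin, Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Ri} E. Rips, Subgroups of small cancellation groups, Bull. London Math. Soc. 14 (1982).
\bibitem{S1} H. Sun, Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups, Duke Math. J. 168 (2019).
\bibitem{S2} H. Sun, Geometrically finite amalgamations of hyperbolic 3-manifold groups are not LERF, Proc. London Math. Soc. 118 (2019).
\bibitem{Th} W. Thurston, Hyperbolic structures on 3-manifolds, II: surface groups and 3-manifolds which fiber over the circle, arXiv:math/9801045.
\end{thebibliography}

\end{document}
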